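\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bs}{\setminus}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title[Homotopy groups of Hurwitz spaces]{Homotopy groups of Hurwitz spaces over Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the space of holomorphic maps of degree $d$ to $\P^1$ whose domain varies over $\T_g$. We show that its natural map to the space of continuous maps is $(d-2)$-connected in every genus, even when the general curve has no holomorphic map of degree $d$. The Riemann--Roch theorem handles small genus, and an induction on complexes of arcs carries the result to every genus without loss. This determines the fundamental groups of these Hurwitz spaces for all $d\ge4$. For a fixed curve we prove the homotopy form of Segal's theorem on spaces of meromorphic functions.
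\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichm\"uller space $\T_g$ and mapping class group $\Gamma_g$. We write $\H_{g,d}$ for the space of pairs $(X,f)$, where $X\in\T_g$ and $f:X\to\P^1$ is holomorphic of degree $d$, with arbitrary ramification. It is a complex manifold of dimension $2g+2d-2$, and its orbifold quotient by $\Gamma_g$ is the Hurwitz space $\M_g(\P^1,d)$. A smooth trivialization of the universal curve gives a map
$$\iota:\H_{g,d}\to\Map_d(S,\P^1)$$
to the space of continuous maps of degree $d$. We ask in what range $\iota$ is a homotopy equivalence.

The question goes back to Segal \cite{Se}, who studied the space $\Hol_d(X)$ of such maps on one curve $X$. He proved that its inclusion in $\Map_d(X,\P^1)$ is a homotopy equivalence up to dimension $d$ in genus zero, and a homology equivalence up to dimension $d-2g$ in genus $g$. He left the homotopy statement in positive genus open. Kallel \cite{K} later treated the fundamental group in large degree, and we know of no proof for the higher homotopy groups. Ayala \cite{Ay} let the curve vary, again for $d$ large compared with $g$. Arguments that treat one curve at a time need such a restriction, since $\Hol_d(X)$ is empty for general $X$ when $2d<g+2$.

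For $g$ large compared with $d$, most of what is known concerns homology. Landesman and Levy \cite{LL} proved homological stability for Hurwitz spaces and found the stable homology of the simply branched ones after inverting $d!$. Ma \cite{Ma} improved the stable range, Bianchi \cite{B2} studied stable rational cohomology for moduli of branched covers, and Wen \cite{Wen} treated the rational Picard group. These results do not give homotopy groups, or information about the infinite cover $\H_{g,d}$. Fundamental groups of trigonal loci were studied by Bolognesi and L\"onne \cite{BL}. A closely related problem is to find the braids that lift to trivial mapping classes under a simple covering. It was studied by Birman and Wajnryb \cite{BW} in degree 3 and by Apostolakis \cite{Ap} in degree 4.

Our first step resembles the method that Walker \cite{Wa} applied to strata of quadratic differentials over $\T_g$. When a divisor has enough free points, the Riemann--Roch theorem and the Abel--Jacobi map reduce a space of holomorphic sections over $\T_g$ to a space of configurations of points. In Section \ref{sec:poles} we apply Riemann--Roch to functions with poles of prescribed orders, where it works only in small genus. We use that case to prove that a certain complex of arcs is highly connected, and the complex then gives the result in every genus. In Section \ref{sec:maps} we let the poles collide, and use a topological Abel--Jacobi map to pass from divisors to continuous maps. We obtain the following.

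\begin{theorem}\label{thm:main}
\ 
\begin{enumerate}
\item For all $g\ge2$ and $d\ge3$, the map $\iota:\H_{g,d}\to\Map_d(S,\P^1)$ is $(d-2)$-connected.
\item For every compact Riemann surface $X$ of genus $g$ and every $d>2g$, the inclusion $\Hol_d(X)\to\Map_d(X,\P^1)$ is $(d-2g)$-connected.
\end{enumerate}
\end{theorem}

Thus $\iota$ is an isomorphism on $\pi_k$ for $k\le d-3$, whatever the genus. Part (1) comes from Theorem \ref{thm:poles}, whose bound is sharp for every odd $d$. For all $d\ge4$ we also obtain the kernel of the lifting homomorphism for simple coverings of the disc (Corollary \ref{cor:lift}) and the fundamental group of $\H_{g,d}$ (Corollary \ref{cor:pi1}).

\section{Background}\label{sec:back}
A space is $(-1)$-connected if it is nonempty, and every space is $n$-connected for $n\le-2$. A map is $n$-connected if its homotopy fibers are $(n-1)$-connected. We write $\|K\|$ for the realization of a semisimplicial space. A semisimplicial map that is $n$-connected in each degree has $n$-connected realization \cite[Lemma 2.4]{ER}.

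Let $\Delta$ be the closed disc obtained by adding a circle at infinity to $\C$.

\begin{definition}
A \textbf{bordered surface of degree $d$} is a compact connected oriented surface $\Sigma$, with a finite set $P$ of interior points and an orientation-preserving covering $\beta:\partial\Sigma\to\partial\Delta$ of degree $d$. We let $L(\Sigma)$ be the set of orientation-preserving branched coverings $f:\Sigma\to\Delta$ extending $\beta$, modulo homeomorphisms of $\Sigma$ isotopic to the identity relative to $\partial\Sigma\cup P$.
\end{definition}

Suppose that $\Sigma$ has genus $g\ge0$ and $\ell$ boundary circles, on which $\beta$ has degrees $d_1,\dots,d_\ell$. Put
$$r=r(\Sigma)=1-\chi(\Sigma)=2g+\ell-1.$$
Each $f\in L(\Sigma)$ has $b=d+r-1$ branch values, counted with multiplicity. The branch values and the points of $f(P)$ are the \textit{special values} of $f$.

We recall the standard local structure of Hurwitz spaces. Choose small disjoint discs about the special values of $f$. The coverings obtained by changing $f$ only over such discs form a basis of neighborhoods of $f$. In particular, the diffeomorphisms of $\Delta$ fixing $\partial\Delta$ act continuously on $L(\Sigma)$. We get coordinates near $f$ by deforming each germ $z^e$ at a ramification point to
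\begin{equation}\label{eq:versal}
z^e+c_{e-2}z^{e-2}+\dots+c_0
\end{equation}
and moving the points of $P$. They make $L(\Sigma)$ a complex manifold of dimension $b+|P|$. Coordinates on $\H_{g,d}$ are obtained in the same way.

There is also an analytic description (compare \cite[\S3]{B1}). Let $\T(\Sigma)$ be the Teichm\"uller space of closed Riemann surfaces $X$ with points $x_1,\dots,x_\ell$, nonzero tangent vectors $v_i$ at the $x_i$, and $|P|$ further points. A marking identifies $\Sigma$ with the real oriented blow-up of $X$ at the $x_i$, and it is prescribed on the boundary by the $v_i$. The space $\T(\Sigma)$ is contractible, and the mapping class group $\Gamma(\Sigma)$, taken relative to $\partial\Sigma\cup P$, acts on it freely and properly. Pulling back the complex structure of $\C$ identifies $L(\Sigma)$ with the space of pairs $(X,f)$, where $X\in\T(\Sigma)$ and $f$ is a meromorphic function with polar divisor $\sum d_ix_i$ such that
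\begin{equation}\label{eq:lead}
f=z_i^{-d_i}(1+O(z_i))\quad\text{in a coordinate $z_i$ at $x_i$ with }dz_i(v_i)=1.
\end{equation}
(If $\Sigma$ is a disc and $P=\emptyset$, we must divide by translations of $X=\P^1$, and $L(\Sigma)=\C^{d-1}$.)

We will quote the following results.

\begin{theorem}\label{thm:facts}
\ 
\begin{enumerate}
\item \textup{(Weiss \cite{We}; see \cite[Proposition 2.6]{GR})} A Serre microfibration with $(n-1)$-connected fibers is $n$-connected. This applies to the restriction of a fiber bundle to an open subset of its total space.
\item \textup{(Hatcher--Wahl \cite[Proposition 7.2]{HW})} On a compact connected oriented surface, fix a boundary point and $s$ interior points. The complex of isotopy classes of systems of arcs from the boundary point to distinct ones of these $s$ points, disjoint except at their start, is $(s-2)$-connected.
\item \textup{(Ong \cite{O})} The $d$th symmetric product of a wedge of $k$ circles is homotopy equivalent to the $d$-skeleton of $(S^1)^k$. Hence its universal abelian cover is $(d-1)$-connected.
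\item \textup{(Hattori \cite{Hat})} For $\ell>n\ge1$ affine hyperplanes in general position in $\C^n$, their equations give an $n$-connected map from their complement to $(\C^*)^\ell$.
\item \textup{(Hamm--L\^e \cite{HL})} If $U$ is the complement of an algebraic hypersurface in an affine space and $\Pi$ is a general affine $n$-plane, then $U\cap\Pi\to U$ is $n$-connected.
\item \textup{(Tougeron \cite{T})} The smooth germs $(\R^2,0)\to(\R^2,0)$ of infinite multiplicity have infinite codimension. By jet transversality, in a generic finite-dimensional family of smooth sections of a complex line bundle on a closed surface, every member has finitely many zeroes.
\end{enumerate}
\end{theorem}

We close this section with two elementary lemmas.

\begin{lemma}\label{lem:filter}
Let a semisimplicial set $K$ be the union of subcomplexes $F_0\subset F_1\subset\cdots$. Suppose that for $m\ge1$ the simplices of $F_m$ not in $F_{m-1}$ are the pairs $(a,c)$, where $a$ runs over some set of $(m-1)$-simplices and $c$ is a possibly empty simplex of a semisimplicial set $K_a$. Suppose that the first $m$ faces of $(a,c)$ lie in $F_{m-1}$, and that the others are the $(a,\partial_jc)$. If each $K_a$ is $(n-m)$-connected and $K$ is $(n-1)$-connected, then $F_0$ is $(n-1)$-connected.
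\end{lemma}

\begin{proof}
We obtain $\|F_m\|$ from $\|F_{m-1}\|$ by attaching the contractible joins $D^{m-1}*\|K_a\|$ along the subspaces $S^{m-2}*\|K_a\|$, which are $(n-1)$-connected. So $F_0\to K$ is $n$-connected.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $M$ be a manifold with a finite filtration by open sets, whose successive differences $M_j$ are submanifolds. Let $u:M'\to M$ be a smooth map transverse to every $M_j$. If each $u^{-1}(M_j)\to M_j$ is $n$-connected, then so is $u$.
\end{lemma}

\begin{proof}
By induction we may assume that there are two strata, a closed submanifold $Z$ and its complement. The real oriented blow-up $\hat M$ along $Z$ is homotopy equivalent to $M\bs Z$, and $M$ is the homotopy pushout of $\hat M\leftarrow\partial\hat M\to Z$. By transversality, $u$ induces a map of these diagrams, and the sphere bundle $\partial\hat M'$ is pulled back from $\partial\hat M$. The map is therefore $n$-connected on all three terms, and hence on the homotopy pushouts.
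\end{proof}

\section{Functions with Prescribed Poles}\label{sec:poles}
This section treats the spaces $L(\Sigma)$, where the orders of the poles are fixed.

\begin{theorem}\label{thm:poles}
For every bordered surface $\Sigma$ of degree $d\ge3$, the space $L(\Sigma)$ is $(d-3)$-connected.
\end{theorem}

The proof takes five lemmas. The first is the case covered by Riemann--Roch. For $P=\emptyset$ it is due to Bianchi \cite{B1}.

\begin{lemma}\label{lem:RR}
If $r(\Sigma)\le d$, then $L(\Sigma)$ is contractible.
\end{lemma}

\begin{proof}
The unmarked disc was described above. In the other cases put $E=\sum(d_i-1)x_i$. Its degree is $d-\ell\ge2g-1$, so $H^1(X,\O(E))=0$ for every $X\in\T(\Sigma)$. Functions satisfying \eqref{eq:lead} therefore exist on every $X$. They form an affine space over $H^0(X,\O(E))$, whose dimension is constant. Thus $L(\Sigma)$ is an affine bundle over $\T(\Sigma)$.
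\end{proof}

To lower $r$ we cut along arcs. Fix an open interval $J\subset\partial\Delta$, ordered by the orientation, and let $I_1,\dots,I_d$ be the components of $\beta^{-1}(J)$.

\begin{definition}
A $p$-simplex of the semisimplicial set $A(\Sigma)$ is an isotopy class of sequences $a=(a_0,\dots,a_p)$ of disjoint, properly embedded, unoriented arcs in $\Sigma\bs P$ with connected complement, such that $a_i$ joins two points of $\beta^{-1}(t_i)$, for some $t_0<\dots<t_p$ in $J$. Isotopies may move the $t_i$. The face maps omit an arc.
\end{definition}

For $d=2$ this is the disordered arc complex of Harr, Vistrup and Wahl \cite{HVW}. The complex depends on $\beta$ only through the intervals $I_j$. Any $d$ intervals with disjoint closures can serve as the $I_j$, provided that each boundary circle contains at least one.

Let $\Sigma_a$ be $\Sigma$ cut along $a$, and call the part of $I_j$ where $t>t_p$ a \textit{terminal interval}. Travel along $\partial\Sigma_a$ in the positive direction. The parameter $t$ increases along each $I_j$, and it is the same at the two ends of each $a_i$, so we must reach a terminal interval. The terminal intervals therefore make $\Sigma_a$ a bordered surface of the same degree $d$, with
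$$r(\Sigma_a)=r(\Sigma)-p-1.$$

These arcs arise from branched coverings, as in \cite{CHS}. Call a special value of $f\in L(\Sigma)$ \textit{free} if it has exactly $d-1$ preimages, none of them in $P$. A \textit{tether system} is a sequence $\gamma=(\gamma_0,\dots,\gamma_p)$ of disjoint arcs in $\Delta$, running from points $t_0<\dots<t_p$ of $J$ to free values, whose interiors avoid $\partial\Delta$ and the special values. The preimage of $\gamma_i$ consists of an arc $a_i$ joining two points of $\beta^{-1}(t_i)$, which we call its \textit{lift}, and $d-2$ slits. We call $\gamma$ \textit{admissible} if cutting along the lifts does not increase the number of components. Let $W(f)$ be the semisimplicial set of isotopy classes of admissible systems.

Tethers were used to study Hurwitz spaces by Ellenberg, Venkatesh and Westerland \cite{EVW}. The next lemma is modeled on Harer's passage from all arcs to nonseparating arcs \cite{Har}.

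\begin{lemma}\label{lem:tether}
If $f$ has $s$ free values, then $W(f)$ is $(s-d-1)$-connected.
\end{lemma}

\begin{proof}
We allow the domain of $f$ to have $c$ components, and prove by induction on $s$ that $W(f)$ is $(s-d+c-2)$-connected. Since $c\le d$, there is nothing to prove for $s=0$. Put $n=s-d+c-1$.

Let $K$ be the complex of all tether systems. Delete small discs about the special values that are not free, and shrink $J$ to a point. Theorem \ref{thm:facts}(2) then shows that $K$ is $(s-2)$-connected, and so $(n-1)$-connected.

Say that $\gamma_i$ \textit{separates} if $a_i$ disconnects a component of the surface cut along $a_0,\dots,a_{i-1}$. Let $F_m$ consist of the systems in which no $\gamma_i$ with $i\ge m$ separates, so that $F_0=W(f)$. A tether that does not separate still does not separate when earlier tethers are omitted. Hence $F_m$ is a subcomplex, and the first $m$ faces of its simplices lie in $F_{m-1}$.

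A simplex of $F_m$ not in $F_{m-1}$ starts with a system $\gamma=(\gamma_0,\dots,\gamma_{m-1})$ whose last tether separates. Let $f'$ be the covering induced by $f$ over the disc slit along $\gamma$. The rest of the simplex is an arbitrary admissible system for $f'$, starting in the part of $J$ after $t_{m-1}$. Now $f'$ has $s-m$ free values, and its domain has at least $c+1$ components. By induction $W(f')$ is $(n-m)$-connected, and Lemma \ref{lem:filter} applies.
\end{proof}

We now let $f$ vary. Write $L=L(\Sigma)$, and let $L_p$ be the set of pairs $(f,\gamma)$ with $\gamma$ a $p$-simplex of $W(f)$. A small deformation of $f$ keeps free values free, and we carry $\gamma$ along by moving its tips. This defines a topology in which $L_p\to L$ is a local homeomorphism. A special value may split into a cluster under the deformation, but we recover $\gamma$ by forgetting all but one value in each cluster. So distinct classes stay distinct, and $L_p$ is Hausdorff. Thus $L_\bullet$ is a semisimplicial complex manifold, with an augmentation
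$$\varepsilon:\|L_\bullet\|\to L.$$

\begin{lemma}\label{lem:resolve}
The map $\varepsilon$ is $(r-1)$-connected.
\end{lemma}

\begin{proof}
Let $N=b+|P|=\dim_\C L$, and let $\delta(f)\in\Sym^N\C$ be the sum of the branch divisor and the images of the points of $P$. The map $\delta$ is holomorphic with discrete fibers. Let $e(f)$ be $N$ minus the number of distinct special values. Then $\{e\ge k\}$ is a closed analytic set of complex codimension at least $k$. The multiple points of $\delta(f)$ have total multiplicity at most $2e(f)$, so $f$ has at least $b-2e(f)$ free values. By Lemma \ref{lem:tether},
\begin{equation}\label{eq:W}
W(f)\text{ is }(r-2-2e(f))\text{-connected.}
\end{equation}

We deal first with $\pi_0$ and $\pi_1$. Let $L^\circ=\{e=0\}$, and let $L^\circ_p\subset L_p$ be its preimage. These are complements of hypersurfaces, so $L^\circ\to L$ and $\|L^\circ_\bullet\|\to\|L_\bullet\|$ are $1$-connected. The map $\|L_\bullet^\circ\|\to L^\circ$ is a fiber bundle with $(r-2)$-connected fibers. This proves the lemma for $r\le2$.

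Let $r\ge3$. Then $\varepsilon$ is a bijection on components, and on each component we have surjections
$$\pi_1(L^\circ)\cong\pi_1\|L^\circ_\bullet\|\to\pi_1\|L_\bullet\|\to\pi_1(L).$$
The kernel of the composite is normally generated by small loops around $L\bs L^\circ$ at points $f$ with $e(f)=1$. At such a point $W(f)$ is nonempty by \eqref{eq:W}, so $L_0\to L$ has a local section. The loop therefore dies in $\pi_1\|L_\bullet\|$. Hence $\varepsilon$ is an isomorphism on $\pi_1$.

Now replace $L$ by the universal cover of one of its components, and $L_\bullet$ by its pullback. By the relative Hurewicz theorem it is enough to show that $H_i(L,\|L_\bullet\|)=0$ for $i\le r-1$. Put $L_{-1}=L$, and let $\F_p$ be the direct image with proper supports of $\Z$ under $L_p\to L$. The stalk of $\F_p$ at $f$ is free on the $p$-simplices of $W(f)$. The face maps make $\F_\bullet$ a bounded complex of sheaves, with $\F_p$ in cohomological degree $-p$. Its $j$th homology sheaf $\mathcal G_j$ has stalks $\tilde H_j(W(f))$.

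We have $R\Gamma_c(L;\F_p)=R\Gamma_c(L_p;\Z)$. Poincar\'e duality identifies this with the singular chain complex of $L_p$ shifted by $2N$, naturally for orientation-preserving local homeomorphisms. Therefore
$$\mathbb H_c^{2N-n}(L;\F_\bullet)\cong H_{n+1}(L,\|L_\bullet\|).$$
In the hypercohomology spectral sequence, $H^i_c(L;\mathcal G_j)$ contributes to $n=2N-i+j$. By \eqref{eq:W}, the sheaf $\mathcal G_j$ vanishes outside the closed set $\{2e\ge r-1-j\}$, whose real dimension is at most $2N-(r-1-j)$. A nonzero term thus has $i\le2N-(r-1-j)$, that is, $n\ge r-1$. This gives the required vanishing.
\end{proof}

The isotopy class of the lifts is locally constant on $L_p$, so lifting defines a semisimplicial map $L_\bullet\to A(\Sigma)$.

\begin{lemma}\label{lem:cut}
The preimage $L_a\subset L_p$ of a $p$-simplex $a$ of $A(\Sigma)$ is weakly equivalent to $L(\Sigma_a)$.
\end{lemma}

\begin{proof}
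Fix $t_0<\dots<t_p$. Let $\mathcal E$ be the space of systems of disjoint smooth arcs in $\Delta$ that leave $\partial\Delta$ transversely at the $t_i$ and otherwise lie in the interior. Shrinking the arcs shows that $\mathcal E$ is weakly contractible. Let $E_a\subset L\times\mathcal E$ consist of the pairs $(f,\gamma)$ such that $\gamma$ is a tether system for $f$ whose lifts represent $a$.

The map $E_a\to L_a$ is a microfibration. Indeed, locally in $L_a$ we may hold the tethered values still by a continuous family of diffeomorphisms of $\Delta$, and then $E_a$ becomes an open subset of a product. Each fiber is the space of representatives of one isotopy class of arc systems, which is weakly contractible \cite{Gr}. So $E_a\to L_a$ is a weak equivalence by Theorem \ref{thm:facts}(1).

The map $E_a\to\mathcal E$ is a fiber bundle, by isotopy extension and the action of the diffeomorphisms of $\Delta$ on $L$. It remains to identify its fiber over a system $\gamma$.

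For $f$ in this fiber, $f^{-1}(\gamma)$ consists of arcs representing $a$ together with slits, so its isotopy class does not depend on $f$. We may thus choose representatives for which $f^{-1}(\gamma)$ is a fixed set $G$ and $f|_G$ is a fixed map. Cutting $\Sigma$ along $G$ gives a copy of $\Sigma_a$. Each $f$ induces a branched covering from it to the slit disc, with fixed boundary values, and every such covering glues back to a point of the fiber. A homeomorphism that fixes $G$ pointwise and is isotopic to the identity relative to $\partial\Sigma\cup P$ is also isotopic to the identity relative to $G\cup\partial\Sigma\cup P$. So cutting is a bijection from the fiber to $L(\Sigma_a)$. It matches the basic neighborhoods of Section \ref{sec:back}, and is therefore a homeomorphism.
\end{proof}

The last two lemmas let us pass between $L(\Sigma)$ and $A(\Sigma)$ in either direction. We use them first to learn about $A(\Sigma)$.

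\begin{lemma}\label{lem:arcs}
For $d\ge3$, the complex $A(\Sigma)$ is $\min(r-2,d-3)$-connected.
\end{lemma}

\begin{proof}
Suppose that $r\le d$. By Lemma \ref{lem:RR}, the space $L(\Sigma)$ and all the $L(\Sigma_a)$ are contractible. So $\|L_\bullet\|$ is $(r-2)$-connected by Lemma \ref{lem:resolve}, and it is weakly equivalent to $\|A(\Sigma)\|$ by Lemma \ref{lem:cut}.

We continue by induction on $r-d$, treating all degrees at once. Let $r\ge d+1$. Add one more interval $I_0$ to $\partial\Sigma$. This gives a bordered surface $\Sigma^+$ of degree $d+1$ with the same $r$, and by induction $K=A(\Sigma^+)$ is $(d-2)$-connected.

Let $F_m\subset K$ consist of the sequences in which no $a_i$ with $i\ge m$ has an end on $I_0$. This is a subcomplex, the first $m$ faces of its simplices lie in $F_{m-1}$, and $F_0=A(\Sigma)$. A simplex of $F_m$ not in $F_{m-1}$ starts with a sequence $a=(a_0,\dots,a_{m-1})$ whose last arc has an end on $I_0$. The rest of it is an arbitrary simplex of $A(\Sigma')$, possibly empty, where $\Sigma'$ is obtained from $\Sigma^+_a$ by forgetting the terminal interval of $I_0$. If this leaves a boundary circle without intervals, we collapse that circle to a new point of $P$.

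The surface $\Sigma'$ has degree $d$, and $r(\Sigma')$ is $r-m$ or $r-m-1$. By induction, $A(\Sigma')$ is $\min(r-m-3,d-3)$-connected. Since $r\ge d+1$ and $m\ge1$, it is $(d-2-m)$-connected. Lemma \ref{lem:filter} with $n=d-2$ shows that $A(\Sigma)$ is $(d-3)$-connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
Fix $d$ and use induction on $r$. Lemma \ref{lem:RR} covers $r\le d$, so let $r>d$. Every $L(\Sigma_a)$ is $(d-3)$-connected by induction. By Lemma \ref{lem:cut}, the map $\|L_\bullet\|\to\|A(\Sigma)\|$ is then $(d-2)$-connected. Its target is $(d-3)$-connected by Lemma \ref{lem:arcs}, and hence so is $\|L_\bullet\|$. Since $\varepsilon$ is $(r-1)$-connected and $r-1\ge d$, the same holds for $L(\Sigma)$.
\end{proof}

The following example shows that the bound is sharp for each odd $d\ge3$. Write $d=2g-1$, and take $\ell=1$ and $P=\emptyset$. Let $Z\subset\T(\Sigma)$ be the locus where $(2g-2)x_1$ is a canonical divisor. It is the preimage of the minimal stratum of Abelian differentials, and is a nonempty closed complex submanifold of codimension $g-1$. Over its complement, the proof of Lemma \ref{lem:RR} shows that $L(\Sigma)$ is an affine bundle. Over $Z$ the fibers are empty, because there $h^0((2g-1)x_1)=g=h^0((2g-2)x_1)$. The Thom isomorphism gives
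$$H_{d-2}(L(\Sigma))\cong H_{2g-2}(\T(\Sigma),\T(\Sigma)\bs Z)\cong H_0(Z)\ne0.$$
Here the first nonzero reduced homology group of $L(\Sigma)$ counts the components of a stratum over Teichm\"uller space.

We give one application now. Let $P=\emptyset$, and let $f:\Sigma\to\Delta$ have $b$ distinct branch values. A braid on these values is \textit{liftable} if it lifts to a homeomorphism of $\Sigma$ fixing $\partial\Sigma$ pointwise. Lifting gives a homomorphism $\Lambda$ from the group of liftable braids to $\Gamma(\Sigma)$. An arc $\alpha$ between two branch values, avoiding the others, determines a half twist $\sigma_\alpha$. It also determines two transpositions, the monodromies about its ends as seen from its midpoint.

\begin{corollary}\label{cor:lift}
If $d\ge4$, then $\Lambda$ is onto. Its kernel is generated by the braids $\sigma_\alpha^3$ for which the two transpositions do not commute, and the braids $\sigma_\alpha^2$ for which they are disjoint.
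\end{corollary}

\begin{proof}
The quotient $L^\circ/\Gamma(\Sigma)$ covers the space of configurations of $b$ points in $\C$, and its fundamental group at $f$ is the group of liftable braids. The homomorphism $\Lambda$ is the monodromy of the covering $L^\circ\to L^\circ/\Gamma(\Sigma)$. Since $L$ is connected, so is $L^\circ$. Hence $\Lambda$ is onto, with kernel $\pi_1(L^\circ)$.

Since $L$ is simply connected, $\pi_1(L^\circ)$ is generated by conjugates of small loops around points with $e=1$. At such a point, either there is a germ $z^3$, or two simple ramification points have the same image. The critical values of $z^3+c_1z+c_0$ differ by a constant multiple of $c_1^{3/2}$, so in the first case the loop is some $\sigma_\alpha^3$. In the second case it is some $\sigma_\alpha^2$. Conversely, each listed braid lifts to a homeomorphism supported in a disjoint union of discs, and so lies in the kernel.
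\end{proof}

Surjectivity results of this kind are classical \cite{BE}. The content of the corollary is the description of the kernel in every degree $d\ge4$.

\section{Comparison with Continuous Maps}\label{sec:maps}
We now prove Theorem \ref{thm:main} by factoring both of its maps through a space of divisors. Let $B$ be either $\T_g$ or a single Riemann surface $X$, and identify the underlying surfaces with $S$. Let $\Sym^d_B$ be the space of pairs $(X,D)$, where $X\in B$ and $D$ is an effective divisor of degree $d$ on $X$. It is a complex manifold homeomorphic to $B\times\Sym^dS$. Write $s_D$ for the canonical section of $\O(D)$.

Let $Y_B$ be the space of triples $(X,D,s)$, where $s$ is a \textit{continuous} section of $\O(D)$ that vanishes at no point of $D$. There is a map
$$\psi:Y_B\to\Map_d(S,\P^1),\qquad(X,D,s)\mapsto s/s_D.$$
The triples with $s$ holomorphic form $\H_{g,d}$ or $\Hol_d(X)$, and on these subspaces $\psi$ restricts to the maps of Theorem \ref{thm:main}. We need three lemmas.

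\begin{lemma}\label{lem:AJ}
The map $\psi$ is $d$-connected.
\end{lemma}

\begin{proof}
Let $E$ be the space of tuples $(X,D,s,\sigma)$, where $(X,D,s)\in Y_B$ and $(\sigma_\tau)_{0\le\tau\le1}$ is a path of continuous sections of $\O(D)$. We require that $\sigma_0=s_D$ and that no $\sigma_\tau$ has a common zero with $s$. The constant paths form a deformation retract of $E$, which is a copy of $Y_B$. So it suffices to show that the map $\pi(X,D,s,\sigma)=s/\sigma_1$ is $d$-connected.

For a continuous map $f$, let $u_f$ and $w_f$ be the sections of $f^*\O(1)$ pulled back from the homogeneous coordinates, so that $f=w_f/u_f$. Put $Z_f=f^{-1}(0)$. If $f=s/\sigma_1$, there is a unique isomorphism $\varphi:\O(D)\to f^*\O(1)$ taking $(\sigma_1,s)$ to $(u_f,w_f)$. A point of $\pi^{-1}(f)$ is therefore the same as a pair $(X,D)$, an isomorphism $\varphi$ of topological line bundles, and a path of sections from $\varphi(s_D)$ to $u_f$, none of which has a zero on $Z_f$. Without this last condition the data form a fiber bundle over $\Map_d(S,\P^1)$. The condition is open, so $\pi$ is a microfibration.

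Suppose that $Z=Z_f$ is finite. It is nonempty because $d>0$. The divisor $D$ must avoid $Z$, and $\pi^{-1}(f)$ is a fiber bundle over $B\times\Sym^d(S\bs Z)$. The isomorphisms $\varphi$ form a torsor under $\Map(S,\C^*)$. The space of sections with no zero on $Z$ is equivalent to $(\C^*)^Z$ by evaluation. Hence the fiber of this bundle is equivalent to the homotopy fiber of $\Map(S,\C^*)\to(\C^*)^Z$, and so to the discrete set $H^1(S,Z;\Z)$.

Thus $\pi^{-1}(f)$ is weakly equivalent to a principal $H^1(S,Z;\Z)$-covering of $B\times\Sym^d(S\bs Z)$. Its sheets over $D$ are the homotopy classes of isomorphisms $\varphi$ that take $s_D$ to $u_f$ along $Z$. To find the monodromy along a loop of divisors, consider the bundle $\O(D)$ on $S^1\times S$, trivialized by $s_D$ on $S^1\times Z$. The monodromy is the component of its relative Chern class in $H^1(S^1)\otimes H^1(S,Z)$, and that Chern class is dual to the track of the divisor. So, up to sign, the monodromy is the Abel--Jacobi isomorphism
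$$H_1(\Sym^d(S\bs Z))\cong H_1(S\bs Z)\cong H^1(S,Z).$$
The covering is therefore the universal abelian cover. Since $B$ is contractible and $S\bs Z$ is homotopy equivalent to a wedge of circles, $\pi^{-1}(f)$ is $(d-1)$-connected by Theorem \ref{thm:facts}(3).

Now take a family of maps $f$ parametrized by a disc $D^k$ with $k\le d$, and a lift to $E$ over $\partial D^k$. The family gives a line bundle on $D^k\times S$, with sections $u$ and $w$. This bundle is isomorphic to the pullback of a smooth bundle on $S$. By Theorem \ref{thm:facts}(6), we may approximate $w$ uniformly by a section $w'$ with finitely many zeroes on each copy of $S$. Move $w$ linearly to $w'$, keeping $u$ and the data of the lift fixed. By compactness, the nonvanishing conditions persist if $w'$ is close enough to $w$.

We may thus assume that $Z_f$ is finite throughout the family. The pullback of $E$ to $D^k$ is then a microfibration with $(d-1)$-connected fibers, so its total space is $(d-1)$-connected. The lift over $\partial D^k$ extends to a map of $D^k$ into this total space, and its projection to $D^k$ is homotopic to the identity relative to the boundary. Hence $\pi$ is $d$-connected.
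\end{proof}

\begin{lemma}\label{lem:moving}
For $B=\T_g$ and $d\ge3$, the inclusion $\H_{g,d}\to Y_B$ is $(d-2)$-connected.
\end{lemma}

\begin{proof}
We first replace $Y_B$ by a finite-dimensional manifold. Let $Y'$ be the space of triples $(X,D,\xi)$, where $\xi\in H^0(\O(D)|_D)$ vanishes at no point of $D$. In other words, $\xi$ is a principal part with polar divisor exactly $D$. This space is open in a vector bundle over $\Sym^d_B$.

In the fiber product of $Y_B$ and $Y'$ over $\Sym^d_B$, consider the open set where $\operatorname{Re}(s(x)/\xi(x))>0$ for all $x\in D$. Its projections to $Y_B$ and $Y'$ have nonempty convex fibers, so they are weak equivalences by Theorem \ref{thm:facts}(1). The space $\H_{g,d}$ maps to this open set by $s\mapsto(s,s|_D)$. It therefore suffices to show that $\H_{g,d}\to Y'$ is $(d-2)$-connected.

Stratify $Y'$ by the multiplicities $\mu=(d_1,\dots,d_\ell)$ of $D$. The stratum $Y'_\mu$ is a complex submanifold of codimension $d-\ell$, and the strata with at least a given number of parts form an open set. Use the coordinates \eqref{eq:versal} for the germs of $1/f$ at the poles. The equations of $Y'_\mu$ pull back to the vanishing of the corresponding $\sum(d_i-1)=d-\ell$ coordinates. So $\H_{g,d}\to Y'$ is transverse to the strata.

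By Lemma \ref{lem:glue}, it remains to consider the map $\H_\mu\to Y'_\mu$, where $\H_\mu$ is the preimage of the stratum. Keeping only the leading terms of $\xi$ makes $Y'_\mu$ an affine bundle over a connected manifold $Y''_\mu$. Let $\Sigma$ be the bordered surface of genus $g$ with boundary degrees $d_1,\dots,d_\ell$ and with $P=\emptyset$. Sending each $v_i$ to the leading term $z_i^{-d_i}$ of \eqref{eq:lead} defines a covering map $\T(\Sigma)\to Y''_\mu$, and the pullback of $\H_\mu$ under it is $L(\Sigma)$. As $\T(\Sigma)$ is contractible, the homotopy fiber of $\H_\mu\to Y'_\mu$ is equivalent to $L(\Sigma)$. It is $(d-3)$-connected by Theorem \ref{thm:poles}.
\end{proof}

On a fixed curve we use Riemann--Roch directly, as Segal did for homology.

\begin{lemma}\label{lem:fixed}
For $B=\{X\}$ and $n=d-2g\ge1$, the inclusion $\Hol_d(X)\to Y_B$ is $n$-connected.
\end{lemma}

\begin{proof}
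Let $E'$ be the space of pairs $(D,(s_\tau))$, where $(s_\tau)_{0\le\tau\le1}$ is a path of continuous sections of $\O(D)$ with no zeroes on $D$, and $s_0$ is holomorphic. It deformation retracts to $\Hol_d(X)$. Since $d>2g$, the spaces $H^0(X,\O(D))$ form a vector bundle over $\Sym^dX$. Hence the map $E'\to Y_B$ given by $s_1$ is the restriction of a fiber bundle to an open set.

Let $x_1,\dots,x_\ell$ be the distinct points of $D$, and let $U\subset H^0(X,\O(D))$ be the complement of the hyperplanes $s(x_i)=0$. The fiber of $E'$ over $(D,s_1)$ is equivalent to the homotopy fiber of the evaluation map $U\to(\C^*)^\ell$. By Theorem \ref{thm:facts}(1), it suffices to show that this evaluation map is $n$-connected.

Subtracting at most $n+1$ points from $D$ leaves a divisor of degree at least $2g-1$. So any $n+1$ or fewer of the linear forms $s\mapsto s(x_i)$ are independent. If $\ell\le n+1$, the evaluation map is a homotopy equivalence. Otherwise, the hyperplanes cut out an arrangement in general position on a general affine $n$-plane $\Pi$. Then $U\cap\Pi\to(\C^*)^\ell$ and $U\cap\Pi\to U$ are both $n$-connected, by Theorem \ref{thm:facts}(4) and (5). It follows that $U\to(\C^*)^\ell$ is $n$-connected.
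\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Compose the $d$-connected map of Lemma \ref{lem:AJ} with the inclusion of Lemma \ref{lem:moving} for part (1), and with the inclusion of Lemma \ref{lem:fixed} for part (2).
\end{proof}

Larmore and Thomas \cite{LT} (see also \cite{K}) showed that $\pi_1\Map_d(S,\P^1)$ is the following group $G_{g,d}$. It has generators $x_1,\dots,x_g,y_1,\dots,y_g,z$, with $z^{2d}=1$ and $[x_i,y_i]=z^2$, and all other pairs of generators commute.

\begin{corollary}\label{cor:pi1}
Let $g\ge2$ and $d\ge4$. Then $\H_{g,d}$ is connected with fundamental group $G_{g,d}$, and there is an exact sequence
$$1\to G_{g,d}\to\pi_1^{orb}(\M_g(\P^1,d))\to\Gamma_g\to1.$$
Moreover, the orbifold $\M_g(\P^1,d)$ has a $(d-2)$-connected map to the homotopy quotient of $\Map_d(S,\P^1)$ by $\Diff^+(S)$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{thm:main}(1), since $\M_g(\P^1,d)$ is the orbifold quotient of $\H_{g,d}$ by $\Gamma_g$. For the second, let $\hat\H$ be the space of pairs consisting of a complex structure on $S$ and a holomorphic map of degree $d$. By \cite{EE}, it is a principal bundle over $\H_{g,d}$ whose group, the identity component of $\Diff^+(S)$, is contractible. So the equivariant map $\hat\H\to\Map_d(S,\P^1)$ is $(d-2)$-connected, and we pass to homotopy quotients.
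\end{proof}

The homotopy quotient in the corollary is a component of the space of surfaces in the background $S^2$ studied by Cohen and Madsen \cite{CM}. For $k\le d-3$, and $g$ large in terms of $k$ alone, their results therefore identify $H_k(\M_g(\P^1,d);\Z)$ with the homology of a component of $\Omega^\infty(MTSO(2)\wedge S^2_+)$. The example of Section \ref{sec:poles} concerns only Theorem \ref{thm:poles}, and we do not know for which $d$ the bound in Theorem \ref{thm:main}(1) is the best possible.

\end{document}
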